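# Ergodicity and weak mixing of pseudo-integrable systems in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flight-time coordinates turn the level sets of a separable impact system into a family of flat structures on one space. We prove that if this family twists, then almost every member is ergodic and all its eigenfunctions are plane waves. This determines the ergodic components, and decides weak mixing, for twisting separable impact systems with any number of degrees of freedom, including the billiard in every polyhedron. The gas of N hard points on an interval is weakly mixing for all but countably many mass ratios. Billiards in nibbled ellipses are weakly mixing on almost every invariant surface that is not a torus.

## 1. Problems and results

Becker, Elliott, Firester, Gonen Cohen, Pnueli and Rom-Kedar [1] studied two oscillators bouncing off walls aligned with the separating coordinates. Their key observation is that angle coordinates turn each level set into a polygonal billiard whose shape varies with the conserved energies. We apply this picture to two problems that they do not treat.

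1. With three or more degrees of freedom, is almost every level set of the evident integrals ergodic? The force-free case is the ergodicity problem for polyhedral billiards and for the hard-point gas.
2. Are the pseudo-integrable confocal billiards of Dragović and Radnović [2] weakly mixing for almost every caustic?

### Previous results

- For rational polygons, Kerckhoff, Masur and Smillie [3] proved unique ergodicity in almost every direction. Arana-Herrera, Chaika and Forni [4] characterized weak mixing in almost every direction.
- OpenAI [5], building on a framework of Forni and Moll, proved ergodicity and weak mixing for every triangle with an irrational angle.
- Using the Minsky–Weiss criterion [6], unique ergodicity on almost every level set was proved for nibbled ellipses by Frączek [7], and for classes of two-oscillator systems by Frączek and Rom-Kedar [8]. I know of no weak mixing theorem for these families.
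- In dimension three, Beck, Chen and Yang [9] treated right prisms over rational polygons and special polycube manifolds. They pose equidistribution on general polycube manifolds as an open problem.

### New results

A *polyhedron* $P\subset\mathbb R^n$, $n\ge2$, is a finite union of convex $n$-polytopes with connected interior. Attach to it:

- the closure $K\subset O(n)$ of the group generated by the linear parts of the reflections in its facets;
- the subspace $F$ of vectors fixed by the identity component $K^0$;
- the group $\Gamma_F$ generated by the affine reflections in the facets whose normals lie in $F$, and its translation subgroup $\Lambda\subset F$.

Call $P$ *incommensurate* if $\Lambda$ is dense in $F$. This is automatic if $F=0$. For each velocity $w$, the billiard preserves $P\times Kw$ with the measure volume $\times$ Haar.

Write points of $\mathbb R^n$ as $(q_1,\dots,q_m,z)$, with $0\le m\le n$, and let
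$$H=\sum_{j=1}^m\big(\tfrac12p_j^2+V_j(q_j)\big)+\tfrac12|p_z|^2,\qquad V_j\in C^\infty .$$
The particle reflects elastically in a polyhedron $\Omega$. Each facet normal is assumed either to be parallel to a $q_j$-axis or to lie in the $z$-space. The partial energies $e_j=\frac12p_j^2+V_j$ are then conserved.

Let $\Omega(e)$ be the closure of a component of $\operatorname{int}\Omega\cap\{V_j<e_j\ \forall j\}$. Outside a closed null set of $e$, the turning points are nondegenerate and $\Omega(e)$ has locally constant combinatorics. As in [1], the flight times
$$t_j=\int\frac{dq_j}{\sqrt{2(e_j-V_j(q_j))}}$$
map $\Omega(e)$ onto a polyhedron $P(e)$. We have $\dot t_j=\pm1$, and both impacts and turning points become reflections. The level sets are therefore the billiards on
$$\mathcal L(e,v)=P(e)\times K(1,\dots,1,v),\qquad v\in\mathbb R^{n-m}.$$

Let $\ell_{ji}(e_j)$ be the distances between consecutive facet hyperplanes of $P(e)$ perpendicular to the $t_j$-axis. The *twist condition* is:

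**(T)** For each $j$, the derivatives $\ell_{ji}'(e_j)$ are nonzero and have a common sign.

It holds whenever $e_j>\max_\Omega V_j$ for all $j$, and it is vacuous when $m=0$.

**Theorem 1.** For almost every $(e,v)$ satisfying (T), the flow on $\mathcal L(e,v)$ is ergodic, and it is weakly mixing if and only if $P(e)$ is incommensurate.

**Corollary 2.**

(a) For every polyhedron $P$ and almost every $v$, the billiard on $P\times Kv$ is ergodic, and it is weakly mixing if and only if $P$ is incommensurate. If $K=O(n)$, the whole unit-speed billiard flow is weakly mixing.

(b) For $N\ge2$ elastic point masses on an interval, the flow on each positive energy surface is weakly mixing unless $K$ is finite. The exceptions form a countable set of mass ratios, and all have $\arctan\sqrt{m_1/m_2}\in\pi\mathbb Q$.

(c) Glue finitely many unit $n$-cubes into a connected space by pairing their facets by translations. In almost every direction, every half-infinite geodesic is equidistributed.

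Next use elliptic coordinates $(\cosh\xi\cos\phi,\ \sinh\xi\sin\phi)$ in the plane. A *nibbled ellipse* [7] is a table $\{0\le\xi\le h(\phi)\}$, where $h$ is a positive step function that has no jumps on the axes and, in each quadrant, is nonincreasing from the minor axis to the major axis. Each jump creates a reflex corner.

**Theorem 3.** For every nibbled ellipse and almost every caustic, the billiard flow is weakly mixing on each component of the invariant surface whose projection contains a reflex corner. The other components are tori and are not weakly mixing.

In dimension at least three we obtain ergodicity rather than unique ergodicity, apart from (c). Nothing is claimed about levels where (T) fails.

All these results follow from Theorem 4 below. Its long-orbit regularization (Lemma 6), and the scheme of an a priori bound followed by a weak limit, are adapted from [5]. There the flat structure and the eigenvalue are fixed. Here both vary, the eigenvalue only measurably, and we handle this by a Schur multiplier argument.

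## 2. Flat spaces and twist families

A *flat space* is a manifold $M$ with a finite smooth positive measure $\mu$ and $n$ commuting, pointwise independent, divergence-free vector fields, subject to (1) below. The orbits of these fields are the *leaves*, and their constant linear combinations are the *constant fields*.

Write $\nabla$ for the leafwise gradient. For $y\in\mathbb R^n$, write $x+y$ for the time-one image of $x$ under the corresponding field, when it is defined. Let $r(x)$ be the supremum of the radii of balls about $0$ on which $y\mapsto x+y$ is defined. The function $r$ is 1-Lipschitz along leaves. We require
$$\mu\{r<\varepsilon\}\le C\varepsilon^2,\qquad \{r\ge\varepsilon\}\text{ is relatively compact}\qquad(\varepsilon>0).\tag{1}$$
Let $\mathcal D$ be the space of compactly supported $u\in L^2$ with $\nabla u\in L^2$. Constant fields are skew-symmetric on $\mathcal D$.

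Let $X$ be a constant field and $T\ge\varepsilon$. Sampling orbits at times spaced by $\varepsilon$ and using (1) gives
$$\mu\{x:\text{the $X$-orbit of $x$ meets }\{r<3\varepsilon\}\text{ during }[-T,T]\}\le CT\varepsilon.\tag{2}$$
So almost every orbit is complete. By the use of flow boxes, $f\in L^2$ is an eigenfunction of the flow exactly when $Xf=i\alpha f$ in distributions for some $\alpha\in\mathbb R$.

A *twist family* consists of flat structures $M_s$ on one topological space, for $s$ in an interval, with constant fields $X_s,Y_s$ depending smoothly on $s$, such that the following hold.

1. The leaves, the space $\mathcal D$ and the constant in (1) do not depend on $s$. The map $(s,x,y)\mapsto x+_sy$ is continuous and has open domain.
2. We have $\mu_s=w_s\mu$ and $\nabla_s=J_s\nabla$, where $w_s^{\pm1}$ and the matrices $J_s^{\pm1}$ are smooth functions of $s$ with values in $L^\infty(M)$.
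3. There are real $a_{st},b_{st}\in L^\infty(M)$, smooth in $(s,t)$, with
$$X_s=X_t+(s-t)(a_{st}X_t+b_{st}Y_t),\qquad b_{ss}\ge c>0.\tag{3}$$

Condition (3) is a pointwise analogue of the positivity condition of [6].

**Theorem 4.** In a twist family, for almost every $s$, every bounded eigenfunction $f$ of $X_s$ satisfies $Y_sf\in L^2$.

A *plane wave* is a function with $\nabla f=ikf$ for some constant $k\in\mathbb R^n$.

**Lemma 5.** Suppose that on a flat space every $L^2$ function with $\nabla f=0$ is constant, and that every bounded eigenfunction of $X$ has $\nabla f\in L^2$. Then $X$ is ergodic and all its eigenfunctions are plane waves.

*Proof.* An indicator function with an $L^2$ gradient has zero gradient. This gives ergodicity. Hence eigenvalues are simple and eigenfunctions have constant modulus. Each component of $\nabla f$ solves the same eigenvalue equation as $f$, so it is a multiple of $f$. The multiple is imaginary because $|f|$ is constant. ∎

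## 3. Proof of Theorem 4

Write $\langle u,v\rangle=\int u\bar v\,d\mu$ and $\langle u,v\rangle_s=\langle w_su,v\rangle$.

Consider the triples $(s,\alpha,f)$ with $|f|\le1$, $X_sf=i\alpha f$ and $Y_sf\notin L^2$. They form a Borel set, because the last two conditions can be tested on a countable dense subset of $\mathcal D$. Its projection to the $s$-axis is analytic, hence measurable. Suppose that this projection has positive measure.

Measurable selection and Lusin's theorem give a compact set $E_0$ of positive measure and a continuous choice $s\mapsto(\alpha_s,f_s)\in\mathbb R\times L^2$ of such triples. Fix a density point $s_0\in E_0$ and take $\mu=\mu_{s_0}$. Multiply all the $f_s$ by one constant so that $\|f_{s_0}\|=1$. Put
$$L_s=X_s-i\alpha_s,\qquad b_0=b_{s_0s_0}.$$

### 3.1 Regularization

**Lemma 6.** Let $0<\delta<1$. For all sufficiently small $\varepsilon\le\delta$ there is a measurable family $u_s$, $s\in E_0$, such that $u_s$ and all its leafwise derivatives in $M_s$ lie in $\mathcal D$, and
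$$\|u_s-f_s\|\le C\sqrt\delta,\quad \|R^u_s\|\le C\rho_u,\quad \|\nabla u_s\|\le C/\rho_u,\quad \|Y_sR^u_s\|\le C/\sqrt\delta .\tag{4}$$
Here $R^u_s=L_su_s$ and $\rho_u=\varepsilon/\sqrt\delta$.

*Proof.* Drop the index $s$ and put $T=\delta/\varepsilon$. Let $d(x)$ be the distance in time, along the orbit of $x$, to $\{r<3\varepsilon\}$. Put $\chi=\min(1,d/T)$. Then $\chi$ vanishes on $\{r<3\varepsilon\}$ and is $T^{-1}$-Lipschitz along orbits. By (2), it equals 1 outside a set of measure $C\delta$. Thus
$$\|\chi f-f\|\le C\sqrt\delta,\qquad \|L(\chi f)\|=\|(X\chi)f\|\le C\sqrt\delta/T=C\rho_u .$$

Let $U_yg(x)=g(x+y)$, taken to be zero where undefined. This is a contraction of $L^2(\mu_s)$. With a standard mollifier $k_\varepsilon$ supported in $|y|<\varepsilon$, set
$$u=\int k_\varepsilon(y)\,U_y(\chi f)\,dy .$$
This vanishes on $\{r<2\varepsilon\}$ and is an ordinary leafwise convolution on $\{r>\varepsilon\}$. So it has the stated regularity, and $Lu$ is the mollification of $L(\chi f)$. This gives the second and fourth bounds.

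Since $\int k_\varepsilon=1$ and $\int\nabla k_\varepsilon=0$,
$$\|u-f\|+\varepsilon\|\nabla u\|\le C\sqrt\delta+C\sup_{|y|\le\varepsilon}\|U_yf-f\|.$$
The supremum tends to zero with $\varepsilon$, uniformly in $s$. This follows from condition 1, the compactness of $\{f_s\}$ in $L^2$, and the density of $C_c(M)$. ∎

We call these families *approximants*. We write $u\to f$ when $\delta\to0$; then also $\rho_u\to0$.

### 3.2 Kernels

Fix a small $\kappa>0$. Choose $g,\tilde g\in\mathcal D$ within $L^2$-distance $\kappa$ of $f_{s_0}$ and $b_0f_{s_0}$ respectively.

Choose an interval $I_\kappa$ about $s_0$ on which $\|f_s-f_{s_0}\|\le\kappa$ and $\|w_s-1\|_\infty\le\kappa$. Shrink it so that each of the coefficients $a_{st}$, $b_{st}/w_t$ and $w_sb_{st}/w_t$ has an expansion
$$c_{st}=c_{s_0s_0}+\sum_kc_k\,\theta_k(s)\vartheta_k(t),\qquad |\theta_k|,|\vartheta_k|\le1,\quad \sum_k\|c_k\|_\infty\le\kappa .\tag{5}$$
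To obtain it, write $c_{st}-c_{s_0s_0}=(s-s_0)c'+(t-s_0)c''$ and expand smooth periodic extensions of $c',c''$ in Fourier series.

Let $E$ be **any** subset of $E_0\cap I_\kappa$ of positive measure. We use only approximants with $\|u_s-f_s\|\le\kappa$. Constants $C$ are independent of $\kappa,E,\delta,\varepsilon$. Constants $C_\kappa$ may also depend on $\kappa$.

A *Schur multiplier* is a kernel $k(s,t)=\langle p_s,p'_t\rangle$ on $E\times E$, with $p,p'$ bounded measurable maps into a separable Hilbert space. Its norm $\|k\|_{\mathfrak S}$ is the infimum of $\sup\|p\|\sup\|p'\|$. Direct sums and tensor products show that these kernels form a Banach algebra under pointwise multiplication, closed under complex conjugation.

Suppose that $N$ is a bounded kernel and $(s-t)N(s,t)=\langle p_s,p'_t\rangle$. Removing a shrinking neighbourhood of the diagonal gives
$$\iint\varphi(s)\overline{\varphi(t)}N(s,t)\,ds\,dt=\pi\int\varphi(s)\,\langle p_s,\mathcal H(\varphi p')(s)\rangle\,ds,\tag{6}$$
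where $\mathcal H$ is the Hilbert transform. Since $\mathcal H$ is an $L^2$ isometry, the modulus of (6) is at most $\pi\|(s-t)N\|_{\mathfrak S}\|\varphi\|^2$.

### 3.3 Eliminating the eigenvalue

Let $v$ be an approximant and put $W_{st}=a_{st}X_tv_t+b_{st}Y_tv_t$. Note that $\|X_tv_t\|\le C$. By (3),
$$L_sv_t=R^v_t-i(\alpha_s-\alpha_t)v_t+(s-t)W_{st}.\tag{7}$$

The kernel $Z_v=\langle v_t,v_s\rangle_s$ satisfies $\|Z_v-1\|_{\mathfrak S}\le C\kappa\le\frac12$, so $\|1/Z_v\|_{\mathfrak S}\le2$. Pair (7) with $v_s$, use $\langle L_sv_t,v_s\rangle_s=-\langle v_t,R^v_s\rangle_s$, and divide by $Z_v$. This gives
$$i(\alpha_s-\alpha_t)=(s-t)q_v+\omega_v,\qquad q_v=\frac{\langle W_{st},v_s\rangle_s}{Z_v},\qquad \|\omega_v\|_{\mathfrak S}\le C\rho_v .\tag{8}$$

Let $u$ be another approximant and put $D^u_s=w_sY_su_s$. Since $L_s$ and $Y_s$ commute and are skew-symmetric,
$$\langle D^u_s,L_sv_t\rangle=\langle R^u_s,Y_sv_t\rangle_s=-\langle Y_sR^u_s,v_t\rangle_s .\tag{9}$$
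Define $N(s,t)=\langle D^u_s,\,W_{st}-q_v(s,t)v_t\rangle$. Equations (7)–(9) give
$$(s-t)N=\langle R^u_s,Y_sv_t\rangle_s-\langle D^u_s,\,R^v_t-\omega_vv_t\rangle .\tag{10}$$
By (4) and condition 2, the two terms on the right have $\mathfrak S$-norms at most $C\rho_u/\rho_v$ and $C\rho_v/\rho_u$ respectively.

Let $Q_{u,v}(\varphi)$ be the left side of (6) for this $N$. Taking $v=u$, we get
$$|Q_{u,u}(\varphi)|\le C\|\varphi\|^2.\tag{11}$$

### 3.4 An a priori bound

Define a bounded operator $A_u:L^2(E)\to L^2(M)$ by $A_u\varphi=\int\varphi(s)D^u_s\,ds$. For an operator $B$ put
$$m(B)=C\kappa\|B\|+C_\kappa|E|^{1/2}.$$
We claim that
$$\sup_t\|A_u^*v_t\|_{L^2(E)}\le m(A_u),\qquad \sup_s\|q_v(s,\cdot)\|_{L^2(E)}\le m(A_v).\tag{12}$$

For the first bound, replacing $v_t$ by $g$ costs $C\kappa\|A_u\|$, and $|\langle D^u_s,g\rangle|=|\langle u_s,Y_sg\rangle_s|\le C_\kappa$.

For the second,
$$Z_vq_v=\langle a_{st}X_tv_t,v_s\rangle_s+\langle D^v_t,(w_sb_{st}/w_t)v_s\rangle .\tag{13}$$
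The first term is bounded by $C$. In the second, (5) lets us replace the right-hand entry by $\tilde g$, at a cost of $C\kappa\|A_v\|$ in $L^2(dt)$. Then integrate by parts as before. This proves (12).

Now split $Q_{u,v}=Q_1+Q_2-Q_3$ according to the terms containing $b$, $a$ and $q_v$. By (5),
$$Q_1=\langle A_u\varphi,b_0A_v\varphi\rangle+\sum_k\langle A_u(\bar\theta_k\varphi),\,c_kA_v(\vartheta_k\varphi)\rangle .$$
The sum is at most $\kappa\|A_u\|\|A_v\|\|\varphi\|^2$ in modulus.

The term $Q_2$ is the analogous series for $a_{st}$, with $A_v$ replaced by $\psi\mapsto\int\psi(t)X_tv_t\,dt$. Hence $|Q_2|\le C\|A_u\||E|^{1/2}\|\varphi\|^2$.

Finally,
$$Q_3=\iint\varphi(s)\overline{q_v(s,t)}\cdot\overline{\varphi(t)}\langle D^u_s,v_t\rangle\,ds\,dt=\int\overline{\varphi(t)}\,\big\langle A_u\big(\varphi\,\overline{q_v(\cdot,t)}\big),v_t\big\rangle\,dt .$$
Cauchy–Schwarz on $E\times E$ and (12) give $|Q_3|\le m(A_u)m(A_v)\|\varphi\|^2$.

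Taking $v=u$ and using $b_0\ge c$, we obtain
$$c\|A_u\varphi\|^2\le|Q_{u,u}(\varphi)|+\big(C\kappa\|A_u\|^2+C_\kappa|E|\big)\|\varphi\|^2.\tag{14}$$
Fix $\kappa$ so small that $C\kappa\le c/2$. Then (11) shows that $\|A_u\|\le C_\kappa$ for all approximants.

### 3.5 Passing to the limit

As $u\to f$, the uniformly bounded operators $A_u$ converge weakly to the operator $A$ determined by
$$\langle A\varphi,\psi\rangle=-\int_E\varphi(s)\langle f_s,Y_s\psi\rangle_s\,ds\qquad(\psi\in\mathcal D).\tag{15}$$

By (8), as $v\to f$ the kernel $q_v$ converges off the diagonal to the symmetric kernel
$$q=i(\alpha_s-\alpha_t)/(s-t).$$
By (12), for each $s$ the convergence is also weak in $L^2(dt)$.

Expand (13) by (5), so that its last term is expressed through $A_v^*$, and take the weak limit. The result is the same formula for $A$ and $f$. The proof of (12) therefore gives
$$\sup_t\|A^*f_t\|\le m(A),\qquad\sup_s\|q(s,\cdot)\|\le m(A).\tag{16}$$

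Fix a bounded $\varphi$. Let $Q(B)$ be the expression $Q_1+Q_2-Q_3$ with
$$(A_u,\ A_v,\ v_t,\ X_tv_t,\ q_v)\quad\text{replaced by}\quad(B,\ A,\ f_t,\ i\alpha_tf_t,\ q).$$
By (16), the symmetry of $q$ and dominated convergence, $Q(B)$ is continuous along bounded weakly convergent sequences of operators.

Fix $u$ and let $v\to f$. Then $Q_{u,v}(\varphi)\to Q(A_u)$. For $Q_3$, this uses the weak convergence of $q_v(s,\cdot)$ and the uniform convergence of $\langle D^u_s,v_t\rangle$. The last term of (10) tends to zero in $\mathfrak S$. So (6) and (9) yield
$$Q(A_u)=-\pi\int\varphi(s)\,\langle Y_sR^u_s,\mathcal H(\varphi f)(s)\rangle_s\,ds .\tag{17}$$

Now fix $\delta$ and let $\varepsilon\to0$. By (4), $Y_sR^u_s$ stays bounded while $R^u_s\to0$. Hence $Y_sR^u_s\to0$ weakly, and (17) tends to zero by dominated convergence. A diagonal sequence with $\delta\to0$ then gives $Q(A)=0$.

The estimates leading to (14) apply to $Q(A)$, by (16). Since bounded $\varphi$ are dense, they give
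$$\|A\|^2\le C_\kappa|E|.$$
Taking $\varphi=1$ in (15),
$$\Big|\int_E\langle f_s,Y_s\psi\rangle_s\,ds\Big|\le C_\kappa|E|\,\|\psi\| .$$
The set $E\subset E_0\cap I_\kappa$ was arbitrary. So for almost every $s\in E_0\cap I_\kappa$ we have $|\langle f_s,Y_s\psi\rangle_s|\le C_\kappa\|\psi\|$ for all $\psi$ in a countable subset of $\mathcal D$ that is dense in the Sobolev norm. Thus $Y_sf_s\in L^2$, a contradiction. ∎

## 4. Impact systems and polyhedra

### 4.1 Unfolding

Let $\Sigma$ be the set of boundary points near which $P$ is not a half-space. It has codimension at least two. Let $M$ be $(P\setminus\Sigma)\times K$, with $(x,g)$ identified with $(x,Rg)$ whenever $x$ lies on a facet with linear reflection $R$.

The constant field attached to $y\in\mathbb R^n$ moves $x$ with velocity $gy$. The map $(x,g)\mapsto(x,gw)$ makes the billiard on $P\times Kw$ a factor of the flow of the constant field $w$.

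We have $r(x,g)\ge\operatorname{dist}(x,\Sigma)$. Near each $x_0\in\Sigma$ the polyhedron is a cone with apex $x_0$, so $r(x,g)\le|x-x_0|$ there. Hence (1) holds.

If $\nabla f=0$, then $f$ depends only on $g$ and satisfies $f(Rg)=f(g)$ for all facet reflections. These generate a dense subgroup of $K$, so $f$ is constant.

### 4.2 Proof of Theorem 1

Work near a parameter satisfying (T), and vary one coordinate of $(e,v)$ at a time.

If $s=v_i$, the flat structure is fixed. Then (3) holds with $a=0$, $b=1$ and $Y$ the corresponding coordinate field.

Let $s=e_j$. Between consecutive facet hyperplanes perpendicular to the $t_j$-axis, $P(e)$ is the product of an interval of length $\ell_{ji}(s)$ and a fixed cross-section. Rescaling these intervals identifies the unfoldings for different $s$ by leafwise bi-Lipschitz, piecewise affine maps. Conditions 1 and 2 follow. Let $Y_s$ be the constant field of the $j$-th coordinate. On the $i$-th slab,
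$$X_s-X_t=\Big(\frac{\ell_{ji}(t)}{\ell_{ji}(s)}-1\Big)Y_t .$$
Thus $a=0$ and $b_{ss}=-\ell_{ji}'/\ell_{ji}$. By (T), condition (3) holds after changing the sign of $Y$ if necessary.

The exceptional sets are analytic, as in Section 3, so Fubini's theorem applies. By Theorem 4, for almost every $(e,v)$ all $n$ derivatives of every bounded eigenfunction lie in $L^2$. By Lemma 5, the flow on $M$ is ergodic and its eigenfunctions are plane waves. In particular, its factor $\mathcal L(e,v)$ is ergodic.

*The incommensurate case.* A nonzero plane wave has the form $f(x,g)=c(g)e^{i\,gk\cdot x}$. For $h\in K$, the function $f(x,gh)$ is a plane wave with vector $hk$. Plane waves with distinct vectors are orthogonal, so the orbit $Kk$ is countable. Hence $k\in F$.

Extend $f$ to $\mathbb R^n\times K$ by the same formula. The gluing rule says that $f(\sigma x,Rg)=f(x,g)$ for every affine facet reflection $\sigma$ with linear part $R$. So $f$ is invariant under translation by $\Lambda$. This means that $gk\cdot\Lambda\subset2\pi\mathbb Z$ for almost every $g$. If $\Lambda$ is dense in $F$, then $k=0$ and $f$ is constant. This proves weak mixing.

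*The remaining case.* Choose $k\in F\setminus\{0\}$ with $k\cdot\Lambda\subset2\pi\mathbb Z$. The group $K$ preserves $F$ and acts on it through the finite group $K/K^0$. In particular, every facet normal lies in $F$ or in $F^\perp$.

For $g\in K$, choose $\gamma\in\Gamma_F$ whose linear part agrees with $g$ on $F$, and set
$$f(x,g)=e^{i\,k\cdot\gamma^{-1}x}.$$
This is independent of the choice of $\gamma$, respects the gluing, and is a nonconstant plane wave. For almost every $v$, the vector $g(1,\dots,1,v)$ determines $g|_F$. So $f$ descends to $\mathcal L(e,v)$, which is therefore not weakly mixing. ∎

### 4.3 Proof of Corollary 2

(a) This is the case $m=0$. If $K=O(n)$, then $F=0$, and all positive speeds are equivalent by rescaling time.

(b) In the coordinates $\sqrt{m_i}\,x_i$, the gas is a billiard in a simplex. In the standard basis $\epsilon_i$, its normals are
$$\epsilon_1,\qquad \epsilon_{i+1}/\sqrt{m_{i+1}}-\epsilon_i/\sqrt{m_i}\quad(1\le i<N),\qquad\epsilon_N .$$
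They span $\mathbb R^N$, and consecutive ones are not orthogonal. So $K$ is irreducible. Eaton and Perlman [10] proved that an infinite irreducible closed subgroup of $O(N)$ that is topologically generated by reflections equals $O(N)$. Hence (a) applies unless $K$ is finite.

If $K$ is finite, the angles between consecutive normals lie in $\pi\mathbb Q$. The squared cosines of the first $N-1$ of these angles are
$$\frac{m_2}{m_1+m_2},\qquad\frac{m_{i-1}m_{i+1}}{(m_{i-1}+m_i)(m_i+m_{i+1})}\quad(1<i<N).$$
They determine the mass ratios successively, which proves the last assertion.

(c) The complement of the codimension-two skeleton is a flat space with one leaf. Varying the direction as in Section 4.2 gives ergodicity in almost every direction. We may also assume that the coordinates of the direction are rationally independent.

We finish with Furstenberg's argument for finite extensions. By Weyl's theorem, any limit of the empirical measures of a geodesic projects to Haar measure on $\mathbb R^n/\mathbb Z^n$. Since the covering is finite, the limit has bounded density. It is invariant, so by ergodicity it is normalized volume. ∎

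## 5. Confocal billiards

### 5.1 A twist criterion for surfaces

Let $S_s$ be translation surfaces with marked vertices, glued in a fixed pattern from polygons depending smoothly on $s$. Let $\eta_s$ and $\tau_s$ be the horizontal and vertical coordinate forms, and let $X_s$ be the vertical field. Let $\eta'=\partial_s\eta_s$, computed using piecewise affine identifications. It is a bounded closed form.

**Lemma 7.** Suppose that at $s_0$ the vertical flow is uniquely ergodic and has no saddle connection, and that $\int\eta\wedge\eta'\ne0$. Then near $s_0$ the surfaces, with their vertices removed, form a twist family with $Y_s$ transverse to $X_s$.

*Proof.* Add a generic constant multiple of $\eta$ to $\tau$. This preserves the vertical flow and removes horizontal saddle connections at $s_0$.

A surface with no horizontal or vertical saddle connections has an $L^\infty$-Delaunay triangulation (see [11]). Each of its triangles is inscribed in an immersed axis-parallel square with no vertex in its interior. Apply this after a horizontal stretch. We obtain triangulations of $S_{s_0}$ whose triangles are inscribed in empty rectangles with an arbitrarily large ratio of height to width.

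As this ratio grows, the widths tend to zero, because the vertical flow is minimal. Thus $\eta(e)\to0$ uniformly over the edges $e$. There are finitely many saddle connections of bounded length, and none is vertical. So, orienting edges upwards, $\tau(e)\to\infty$ uniformly.

Within its rectangle, $e$ is homotopic to a vertical segment of length $\tau(e)$ together with short horizontal segments. Unique ergodicity therefore gives, uniformly,
$$\eta'(e)/\tau(e)\longrightarrow\int\eta\wedge\eta'\Big/\int\eta\wedge\tau\ne0 .$$
Fix a triangulation for which all the $\eta'(e)$ have one sign. It persists for $s$ near $s_0$. Use it to identify the surfaces piecewise affinely; the periods $\eta'(e)$ are unchanged.

A triangle inscribed in a rectangle has edges of both slopes, since otherwise its middle vertex would lie in the interior of the rectangle. So on each triangle $X_{s_0}$ is a positive combination of two upward edges. Hence $\eta'(X)$ has one strict sign on the whole surface.

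With $Y_s$ horizontal, the identity in (3) holds with $b_{st}=\eta_t(X_s)/(s-t)$, so $b_{ss}=-\eta'(X_s)$. Change the sign of $Y$ if necessary. ∎

### 5.2 Angle coordinates

At unit speed the momenta satisfy
$$p_\xi^2=\cosh^2\xi-s,\qquad p_\phi^2=s-\cos^2\phi .$$
The caustic is a hyperbola for $0<s<1$ and an ellipse for $s>1$. Use the variable $\lambda=\cosh^2\xi$ on $\xi$-intervals and $\lambda=\cos^2\phi$ on $\phi$-intervals. Restrict $s$ to an open interval $J$ avoiding $0$, $1$ and the $\lambda$-values of the walls, and follow one component of the level surface.

Weak mixing depends on the time parametrization, so we keep the true time, as in [1]. The closed forms
$$\tau=p_\xi\,d\xi+p_\phi\,d\phi,\qquad \eta=\partial_s\tau=\tfrac12\,(d\phi/p_\phi-d\xi/p_\xi)$$
take the values $1$ and $0$ on the billiard field.

Cut the surface into coordinate rectangles along the axes, the caustic and all wall levels. For such a cell put
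$$\mathsf A=\int|p_\xi|\,d\xi,\qquad \mathsf B=\int|p_\phi|\,d\phi .$$
Then $\mathsf A'=-\ell/4$ and $\mathsf B'=\tilde\ell/4$. Here $\ell$ and $\tilde\ell$ are the integrals, over the two corresponding $\lambda$-intervals, of
$$y=\big(\lambda(\lambda-1)(\lambda-s)\big)^{-1/2}.$$

The normalized primitives of $d\xi/p_\xi$ and $d\phi/p_\phi$ map the cell onto the parallelogram with sides $(\mathsf A',\mathsf A)$ and $(\mathsf B',\mathsf B)$. These parallelograms glue to a translation surface $S_s$ with horizontal form $\eta$. Its vertical form has the same integrals over cell edges as $\tau$. The two differ by $d\psi$ for a continuous function $\psi$.

Thus the billiard and the vertical flow on $S_s$ have the same orbits and the same transverse measures. They also have the same eigenvalues, since multiplication by $e^{\pm i\alpha\psi}$ transfers eigenfunctions.

If there is no reflex corner, the accessible region is a coordinate rectangle or annulus, and $S_s$ is a flat torus. Assume from now on that there is one.

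### 5.3 Periods

Let $\mathcal Pu=\partial_s\big(s(1-s)\partial_su\big)-u/4$ be Legendre's operator. Direct differentiation gives
$$\mathcal Py=\partial_\lambda G,\qquad G(\lambda,s)=\tfrac12|\lambda(\lambda-1)|^{1/2}|\lambda-s|^{-3/2}.\tag{18}$$
So $\mathcal P\ell$ and $\mathcal P\tilde\ell$ are differences of endpoint values of $G$. The endpoints $0$ and $1$ contribute nothing. Nor does an endpoint $\lambda=s$, as one sees by writing the integral as half a contour integral around $s$.

An integral chain of cell edges has $\tau$-period
$$I(s)=\int\nu(\lambda)\frac{|\lambda-s|^{1/2}}{2|\lambda(\lambda-1)|^{1/2}}\,d\lambda$$
and $\eta$-period $I'(s)$. The integral runs over $(0,\min(1,s))\cup(\max(1,s),\infty)$. The multiplicity $\nu$ is a compactly supported step function independent of $s\in J$, and $I$ is analytic on $J$.

**The map $\nu\mapsto I'$ is injective.** By (18), $\mathcal PI'$ is a combination of the linearly independent functions $|\lambda_k-s|^{-3/2}$, where the $\lambda_k$ are the wall values. Its coefficients are nonzero multiples of the jumps of $\nu$. If $I'\equiv0$, then $\nu$ is constant on each of the two ranges. It vanishes on the unbounded range, and then $I'\equiv0$ forces it to vanish on the other.

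A vertical saddle connection has $I(s)>0$ and $I'(s)=0$. By injectivity and analyticity, such connections occur for only countably many $s$.

**The total twist has only isolated zeros.** It is a nonzero constant multiple of $T=\sum_{\rm cells}(\ell\tilde\ell'-\ell'\tilde\ell)$, and
$$\big(s(1-s)T\big)'=\sum_{\rm cells}\big(\ell\,\mathcal P\tilde\ell-\tilde\ell\,\mathcal P\ell\big).\tag{19}$$
Let $\lambda_*>1$ be the largest wall value in the component. Continue (19) analytically into the upper half-plane and let $s\to\lambda_*$. All the $\ell$ and $\tilde\ell$ stay bounded. The only possibly unbounded term is $-G(\lambda_*,s)\sum\tilde\ell$, where the sum is over the cells reaching $\lambda_*$.

Each $\tilde\ell$ has a limit with positive real part. Indeed, the part of its integral lying in $(0,1)$ is positive, and any part in $(1,\lambda_*)$ is imaginary. So (19) is unbounded, and $T\not\equiv0$.

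### 5.4 Proof of Theorem 3

Frączek [7] proved that, for almost every caustic of a nibbled ellipse, the flow on every component is uniquely ergodic. With Section 5.3, this shows that the hypotheses of Lemma 7 hold at almost every $s\in J$. Countably many of the resulting intervals cover almost all of $J$. By Theorem 4 and Lemma 5, for almost every $s$ all eigenfunctions on $S_s$ are plane waves.

Take a closed $\phi$-coordinate curve, and the closed $\xi$-coordinate curves just on either side of a reflex corner. The first has multiplicity supported in $[0,1]$. The other two have multiplicities supported in the upper range. These agree and are nonzero near the lower end of that range, and they differ elsewhere by the monotonicity of $h$. So the three multiplicities are linearly independent. By injectivity, so are the three period functions $\mathbf I=(I_1,I_2,I_3)$.

A nonconstant plane wave on $S_s$ gives $(\alpha,\beta)\ne(0,0)$ with
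$$\alpha\mathbf I(s)+\beta\mathbf I'(s)\in2\pi\mathbb Z^3 .$$
Hence $\det(k,\mathbf I(s),\mathbf I'(s))=0$ for some $k\in\mathbb Z^3\setminus\{0\}$. Up to a nonzero constant, this determinant is the Wronskian of two linearly independent combinations of $I_1,I_2,I_3$. It is analytic and not identically zero. So nonconstant plane waves exist for only countably many $s$, and the flow is weakly mixing for almost every $s$. ∎
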